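\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\E}{\mathbb E}
\newcommand{\tp}{{\mathsf T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{How far the Bilu--Linial signing conjecture fails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $d\ge3$ we construct a connected simple $d$-regular graph whose signings all have norm greater than $2\sqrt{d-1}+10^{-5}(d-1)^{-5/2}$. We also prove that every graph of maximum degree at most $d$ has a signing of norm at most $2\sqrt{d-1}+o(d^{-1/2})$. Thus the Bilu--Linial conjecture holds up to an additive error that tends to zero as the degree grows. The best previous bounds were an excess of order $d^{-15/2}$ and the upper bound $\sqrt{5(d-1)}$. For cacti we show that $d^{-5/2}$ is the exact order of the largest excess. For general graphs the exact order remains open.
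\end{abstract}
\maketitle

\section{Introduction}

\subsection{Problem setup}
Graphs are finite and simple. A \emph{signing} of $G$ is a map $\sigma:E(G)\to\{-1,1\}$. The matrix $A_\sigma=A_\sigma(G)$ has entry $\sigma(xy)$ at each edge $xy$ and zero elsewhere. We write $\norm{\cdot}$ for the operator norm and $\norm{\cdot}_F$ for the Frobenius norm. For $d\ge3$ put
\[
\beta(d)=\sup_G\ \min_\sigma\ \norm{A_\sigma(G)},
\]
where $G$ ranges over graphs of maximum degree at most $d$. The completion in Section~\ref{sec:complete} shows that restricting to $d$-regular graphs gives the same supremum.

The eigenvalues of $A_\sigma$ are the new eigenvalues of the $2$-lift defined by $\sigma$. Motivated by the construction of Ramanujan graphs, Bilu and Linial \cite{BL} conjectured that $\beta(d)\le2\sqrt{d-1}$. Xu \cite{Xu} disproved this for $d=3$, and Beiruty \cite{B1} did so for all $d\ge3$. We study the size of the failure.

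\subsection{Our contribution}
Our first result strengthens these counterexamples.

\begin{theorem}\label{thm:lower}
For every $d\ge3$ there is a connected $d$-regular graph $F$ such that every signing satisfies
\[
\norm{A_\sigma(F)}>2\sqrt{d-1}+10^{-5}(d-1)^{-5/2}.
\]
\end{theorem}

Our main result shows that no counterexample can change the leading constant, or even the term $-1$ under the square root.

\begin{theorem}\label{thm:upper}
For every $\eps>0$ there is $d_0$ such that, for $d\ge d_0$, every graph of maximum degree at most $d$ has a signing with
\[
\norm{A_\sigma}<2\sqrt{d-1}+\frac{\eps}{\sqrt{d-1}}.
\]
\end{theorem}

Together the two theorems give
\[
\beta(d)^2=4(d-1)+o(1),\qquad\text{and}\qquad 2\sqrt{d-1}<\beta(d)<2\sqrt d\quad\text{for large }d.
\]

A \emph{cactus} is a graph whose cycles are pairwise edge-disjoint. The obstructions in \cite{Xu}, in \cite{B1} and in Theorem~\ref{thm:lower} are all induced cacti. For such obstructions our exponent is optimal.

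\begin{theorem}\label{thm:cactus}
Every cactus of maximum degree at most $d$, where $d\ge3$, has a signing with
$\norm{A_\sigma}\le2\sqrt{d-1}+1024(d-1)^{-5/2}$.
\end{theorem}

\subsection{Related work}
Marcus, Spielman and Srivastava \cite{MSS} obtained the bound $2\sqrt{d-1}$ for the largest eigenvalue, which settles the bipartite case. For the norm, Bilu and Linial proved $\beta(d)=O(\sqrt{d\log^3d})$, and Ravichandran and Srivastava \cite{RS} proved $\beta(d)\le2\sqrt{2(d-1)}$; see also \cite{Huang,JSS}. Lin and Zhou \cite{LZ} lowered the coefficient of $\sqrt{d-1}$ to $(3+\sqrt5)/2$. Beiruty lowered it to $1+\sqrt2$ in \cite{B1} and to $\sqrt5$ in \cite{B2}. In the other direction, a remark in \cite{B1} states that $\beta(d)\ge2\sqrt{d-1}+c(d-1)^{-15/2}$ for large $d$.

Placing triangles in a tree and adding the effects at the two ends of the spectrum is Xu's idea. Its formulation through a pair of test vectors, one for $\sigma$ and one for $-\sigma$, is due to Beiruty \cite{B1}. Our gain comes from repeating the triangles in many generations, with long triangle-free stretches below each triangle.

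The proof of Theorem~\ref{thm:upper} starts from the determinant weights and vertex insertions of Jadbabaie, Saberi and Sra \cite{JSS}, which are also used in \cite{B1,B2}. We raise the two determinants to a high power and allow them to be taken over \emph{different} vertex sets. Each end of the spectrum then satisfies its own recursion, similar to that of Heilmann and Lieb \cite{HL}. We control the interaction between the ends by Lindeberg's replacement method (see \cite{Ch}) and by self-consistent resolvent equations of the kind used in random matrix theory (see \cite{AEK}).

\subsection{Organization}
Section~\ref{sec:graph} constructs $F$. Section~\ref{sec:lemmas} states five lemmas, from which Section~\ref{sec:main} derives Theorems~\ref{thm:lower} and~\ref{thm:upper}. The lemmas are proved in Sections~\ref{sec:step}--\ref{sec:seed}, and Theorem~\ref{thm:cactus} in Section~\ref{sec:cactus}. Throughout,
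\[
q=d-1,\qquad u=q^{-1/2}.
\]

\section{The graph and its construction}\label{sec:graph}

The seed and the core below are rooted trees with some additional edges, called \emph{chords}, each of which joins two siblings. Let $|x|$ be the level of a vertex $x$ in the tree. To \emph{continue $x$ for $m$ levels} along some of its children means to make each of those children the root of a complete $q$-ary tree of height $m-1$. Set $k=400$.

\subsection{The seed $\mathcal H$}
Suppose that $q\ge3$. The root $o$ has $q$ children, and each child $v$ of $o$ has $q$ children. Two children $a,b$ of $v$ are joined by a chord, and each of them has $q-1$ children. Continue $v$ for $k$ levels along its other $q-2$ children. Continue $a$ and $b$ for $kq$ levels along all their children.

Suppose that $q=2$. The root $o$ has two children. Each child $w$ of $o$ has two children, one of which we call $v$. The vertex $v$ has two children $a,b$, joined by a chord, and each of these has one child. Continue $w$ for $k$ levels along its other child, and continue $a$ and $b$ for $k$ levels.

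In both cases an endpoint of a chord has $q-1$ children, and all other non-leaves have $q$.

\subsection{Joining seeds to form the core $\mathcal J$}
Let $n=36q^3$. Generation $0$ is one copy of $\mathcal H$. For $1\le j<n$, form generation $j$ by identifying each leaf of generation $j-1$ with the root of a new copy of $\mathcal H$. The result is a connected cactus $\mathcal J$ of maximum degree $d$.

\subsection{Completing the core}\label{sec:complete}
Take two copies of the current graph, and join the two copies of each vertex of degree less than $d$. This raises the minimum degree and preserves connectedness. Starting from $\mathcal J$ and repeating, we reach a connected $d$-regular graph $F$ with $\mathcal J$ as an induced subgraph.

\section{Definitions and lemmas for the main proofs}\label{sec:lemmas}

\subsection{Schur complements and quadratic forms}
We use the following standard facts. A symmetric matrix
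$M=\left(\begin{smallmatrix}a&b^\tp\\ b&D\end{smallmatrix}\right)$, with $a$ a scalar,
is positive definite if and only if $D\succ0$ and $a-b^\tp D^{-1}b>0$. In that case, with $g=(a-b^\tp D^{-1}b)^{-1}$,
\begin{equation}\label{eq:schur}
\det M=\frac{\det D}{g},\qquad
M^{-1}=\begin{pmatrix}0&0\\0&D^{-1}\end{pmatrix}
+g\begin{pmatrix}1\\-D^{-1}b\end{pmatrix}\begin{pmatrix}1\\-D^{-1}b\end{pmatrix}^{\!\tp}.
\end{equation}
Let $s$ be a vector of independent uniform signs. For a symmetric matrix $Q$ with off-diagonal part $Q^\circ$,
\begin{equation}\label{eq:var}
\E(s^\tp Qs-\tr Q)^2=2\norm{Q^\circ}_F^2\le2\norm Q_F^2 .
\end{equation}
By symmetrization, the upper bound holds for every real square matrix. We also use Bonami's inequality \cite[Chapter~9]{OD}: a polynomial $f(s)$ of degree at most two satisfies $\E f^4\le81(\E f^2)^2$.

\subsection{Energy}
Sign $\mathcal H$ or $\mathcal J$ with $+1$ on the tree edges and with signs $z=(z_{ab})$ on the chords. For a real function $\psi$ on the vertices define
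\[
\mathcal E(\psi,z)=\sum_{y\text{ child of }x}u^{2|y|}(\psi_x-\psi_y)^2
+\sum_{\text{chords }ab}u^{2|a|+1}\bigl(u\psi_a^2+u\psi_b^2-2z_{ab}\psi_a\psi_b\bigr).
\]
Put $f_x=u^{|x|}\psi_x$. Expanding the squares and using $qu^2=1$ gives
\begin{equation}\label{eq:energy}
f^\tp(2I-uA_\sigma)f=\mathcal E(\psi,z)+\psi_o^2+\sum_{\text{leaves }x}f_x^2 .
\end{equation}

\subsection{Determinant weights and good pairs}\label{sec:weights}
Let $G$ have vertex set $V$ and maximum degree at most $d$. Fix an integer $p\ge5$ and a number $r\in[2,3]$. The letter $C$ denotes constants depending only on $p$. Write $Q[S]$ for a principal submatrix and $S-v$ for $S\setminus\{v\}$. For $S\subseteq V$ and $\eta\in[0,1]$ set
\[
M_S^\pm=rI\mp uA_\sigma[S],\qquad
R_S^{\pm,\eta}=(M_S^\pm+\eta I)^{-1},\qquad R_S^\pm=R_S^{\pm,0}.
\]
The inverses are used only when $M_S^\pm\succ0$, and they are extended by zero to $V\times V$. Thus $0\preceq R_S^{\pm,\eta}\preceq R_S^\pm$, and $\norm{R_S^{\pm,\eta}}\le1/\eta$ for $\eta>0$.

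For $S,T\subseteq V$ define
\[
w_{S,T}(\sigma)=
\begin{cases}
(\det M_S^+\det M_T^-)^p,&M_S^+\succ0\text{ and }M_T^-\succ0,\\
0,&\text{otherwise},
\end{cases}
\]
with empty determinants equal to one. Let $Z(S,T)$ be the average of $w_{S,T}$ over all signings of $G$. If $Z(S,T)>0$, let $\mu_{S,T}$ be the probability measure on signings proportional to $w_{S,T}$, and let $\E_{S,T}$ be its expectation. The map $\sigma\mapsto-\sigma$ sends $\mu_{S,T}$ to $\mu_{T,S}$ and exchanges $+$ with $-$. Every statement below about $R_S^+$ therefore has a counterpart for $R_T^-$.

Call $(S,T)$ \emph{good} if $Z(S,T)>0$ and the following conditions hold, both as written and with $S$ and $T$ exchanged.
\begin{itemize}
\item[(G1)] $Z(S,T)\ge2^{-p}Z(S-v,T)$ for every $v\in S$.
\item[(G2)] $\E_{S,T}(R_S^+)_{vv}\le1$ for every $v\in S$ with at most $q$ neighbours in $S$.
\end{itemize}
Call $(S,T)$ \emph{admissible} if every other pair $(S',T')$ with $S'\subseteq S$ and $T'\subseteq T$ is good. All such subpairs are then admissible too. The pair $(\varnothing,\varnothing)$ is good. If every admissible pair is good, then $(V,V)$ is good by induction. In that case $Z(V,V)>0$, so some signing has $\norm{A_\sigma}<r\sqrt q$.

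\subsection{Removing a vertex}\label{sec:remove}
Let $(S,T)$ be admissible and let $v\in S$. Let $N$ be the set of neighbours of $v$ in $G$, and put
\[
s=(\sigma(vx))_{x\in N},\qquad \nu=\mu_{S-v,T-v}.
\]
Under $\nu$, the vector $s$ is uniform and independent of all other signs. We write $\E_s$ for the average over $s$ alone. Define
\[
H^\eta=\frac1qR_{S-v}^{+,\eta}[N],\qquad
K^\eta=\frac{\mathbf 1_{v\in T}}qR_{T-v}^{-,\eta}[N],\qquad H=H^0,\quad K=K^0,
\]
\[
X=s^\tp Hs,\qquad Y=s^\tp Ks,\qquad \varphi(y)=(r-y)_+^p .
\]
The matrices $H^\eta$ and $K^\eta$ do not depend on $s$. By \eqref{eq:schur},
\begin{equation}\label{eq:density}
\varrho:=\frac{d\mu_{S-v,T}}{d\nu}=\frac{\varphi(Y)}{\E_\nu\varphi(Y)},\qquad
w_{S,T}=\varphi(X)\,w_{S-v,T},\qquad (R_S^+)_{vv}=\frac1{r-X}.
\end{equation}
Here $w_{S,T}$ vanishes wherever $w_{S-v,T}$ does, and the last identity holds where $w_{S,T}>0$.

\subsection{Auxiliary lemmas}
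The first lemma is all that Theorem~\ref{thm:lower} needs.

\begin{lemma}\label{lem:seed}
Define $\alpha>0$ by $\alpha^2\sum_xu^{2|x|}=1$, where the sum is over the leaves of $\mathcal H$. For each choice $z$ of chord signs on $\mathcal H$ there is a function $\psi^z$, equal to $1$ at $o$ and to $\alpha$ at every leaf, such that
\[
\mathcal E(\psi^z,z)+\mathcal E(\psi^{-z},-z)\le-\tfrac29u^6,\qquad
\sum_{x\ne o}u^{2|x|}(\psi^z_x)^2\le5000 .
\]
\end{lemma}

The next two lemmas control the interaction between the two ends of the spectrum.

\begin{lemma}\label{lem:gauss}
Let $K\succeq0$ be any matrix, and let $s$ be a vector of independent uniform signs.
\begin{enumerate}
\item[(i)] If $Q\succeq0$, then
\[
\E\bigl[(s^\tp Qs-\tr Q)\varphi(s^\tp Ks)\bigr]\le C\Bigl(\sum_iQ_{ii}K_{ii}+\tr Q\sum_iK_{ii}^2\Bigr).
\]
\item[(ii)] If $Q$ is symmetric with zero diagonal, then $\E[s^\tp Qs\,\varphi(s^\tp Ks)]$ differs from $2\varphi'(\tr K)\tr(QK)$ by at most
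\[
C\Bigl(\norm Q\,\norm K_F\tr K+\norm Q_F\sum_iK_{ii}^2+\norm Q\sum_iK_{ii}^{3/2}\Bigr).
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:step}
There is $L=L(p)>0$ such that, for $q\ge2L+2$, the following hold in the setting of Section~\ref{sec:remove}.
\begin{enumerate}
\item[(a)] $Z(S,T)\ge2^{-p}Z(S-v,T)>0$.
\item[(b)] $\E_{S-v,T}\tr H\le|N\cap S|/q$, and
\[
\norm{(R_S^+)_{vv}}_{L^p(\mu_{S,T})}\le\bigl(r-\E_{S-v,T}\tr H-L/q\bigr)^{-1}.
\]
\item[(c)] For $x\in N$, both $qH_{xx}$ and $qK_{xx}$ have $L^p(\nu)$ norm at most $2$. Moreover $\varrho\le6^p$ and $d\mu_{S,T}/d\nu\le36^p$.
\end{enumerate}
\end{lemma}

In the last two lemmas we assume $2\le r\le2+1/q$. Asymptotic notation refers to $d\to\infty$ with $p$ and $\eta$ fixed. It is uniform in $G$, in $r$, in the admissible pair and in all vertices.

\begin{lemma}\label{lem:diag}
There are deterministic vectors $\gamma^\eta(S)\in[0,1]^V$, vanishing outside $S$ and satisfying $0\le\gamma_x^0(S)-\gamma_x^\eta(S)\le\sqrt\eta$, with the following property. For $\eta\in[0,1]$, every admissible $(S,T)$ and every $x\in V$,
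\[
\E_{S,T}\bigl((R_S^{+,\eta})_{xx}-\gamma_x^\eta(S)\bigr)^2=o(1).
\]
\end{lemma}

\begin{lemma}\label{lem:off}
In the setting of Section~\ref{sec:remove}, let $\eta\in(0,1]$ and $\Xi=(H^\eta)^\circ$. Put
\[
\tau=\frac{2|E(G[N\cap S])|}{d^2}\in[0,1],\qquad
\delta=\frac1d\sum_{x\in N\cap S}\bigl(1-\gamma_x^\eta(S-v)^2\bigr).
\]
Then
\[
q\,\E_\nu\tr(\Xi K^\eta)\ge-\tau-o(1),\qquad
q\,\E_\nu\norm\Xi_F^2\ge\tau+\tau^2-5\delta-o(1).
\]
\end{lemma}

\section{Proofs of Theorems~\ref{thm:lower} and~\ref{thm:upper}}\label{sec:main}

We begin with the ideas. For the lower bound, each generation of seeds lowers the average energy of two test vectors by a multiple of $u^6$, and the boundary cost is bounded. For the upper bound, we verify (G2) by induction. The triangles through $v$ correlate the two ends of the spectrum, at a cost of about $2p\tau/q$. The weight $\varphi(X)$ favours small values of $X$, and so turns the fluctuations of $X$ into a gain of about $2(p-1)(\tau+\tau^2)/q$. The term $\tau^2$ comes from the $4$-cycles that these triangles force. For large $p$ the net cost is below $\eps/q$.

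\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Since $A_\sigma(\mathcal J)$ is a principal submatrix of $A_\sigma(F)$, it is enough to treat $\mathcal J$. Conjugating by a diagonal sign matrix, we make all tree edges positive. Each chord then carries the product of the signs on its triangle; call these signs $z$. The same operation applied to $-\sigma$ produces the chord signs $-z$. Let $A^+$ and $A^-$ be the resulting matrices. Both have norm $\norm{A_\sigma(\mathcal J)}$.

On each seed of generation $j$, let $\psi^\pm$ be $\alpha^j$ times the function that Lemma~\ref{lem:seed} provides for the restriction of $\pm z$. These definitions agree where seeds meet. Put $f_x^\pm=u^{|x|}\psi_x^\pm$. By the choice of $\alpha$, the sum of $(f_x^\pm)^2$ over the roots of any one generation is $1$, and so is its sum over the leaves of $\mathcal J$. Hence \eqref{eq:energy} and Lemma~\ref{lem:seed} give
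\[
\sum_\pm(f^\pm)^\tp(2I-uA^\pm)f^\pm\le4-\tfrac29nu^6=-4,\qquad
\sum_\pm\norm{f^\pm}_2^2\le2(1+5000n).
\]
It follows that
\[
u\norm{A_\sigma(\mathcal J)}\ge2+\frac2{1+180000q^3}>2+10^{-5}q^{-3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may assume $\eps\le1$. Fix an integer $p\ge\max\{5,1+1/\eps\}$ and set $r=2+\eps/q$. By Section~\ref{sec:weights}, Lemma~\ref{lem:step}(a) and symmetry, it suffices to prove (G2) for admissible pairs when $d$ is large.

Suppose instead that $(S,T)$ is admissible, $v\in S$, $|N\cap S|\le q$ and $\E_{S,T}(R_S^+)_{vv}>1$. We use the notation of Section~\ref{sec:remove} and Lemma~\ref{lem:off}, with $\eta\in(0,1]$ to be chosen last. Write $\E'=\E_{S-v,T}$ and
\[
t=X-r+1,\qquad \omega(t)=t\bigl(1-(1-t)_+^{p-1}\bigr).
\]
By \eqref{eq:density}, our supposition says that $\E'(1-t)_+^{p-1}>\E'(1-t)_+^p$. Equivalently,
\begin{equation}\label{eq:contra}
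\E't>\E'\omega(t).
\end{equation}

\emph{Preliminary estimates.}
The matrices $\widetilde H=H-H^\eta$ and $\widetilde K=K-K^\eta$ are positive semidefinite. By Lemma~\ref{lem:diag} for the pair $(S-v,T-v)$, the variables $q\widetilde H_{xx}$ and $q\widetilde K_{xx}$ have $L^2(\nu)$ norm at most $\sqrt\eta+o(1)$. Cauchy--Schwarz and Lemma~\ref{lem:step}(c) give
\begin{equation}\label{eq:small}
q\,\E_\nu\sum_{x\in N}\Bigl(\widetilde H_{xx}K_{xx}+K_{xx}^2\tr\widetilde H+H_{xx}\widetilde K_{xx}+H_{xx}\widetilde H_{xx}\Bigr)\le C\sqrt\eta+o(1).
\end{equation}
All terms in this sum are nonnegative.

Lemma~\ref{lem:diag} also shows that $\tr K$ is within $o(1)$ in $L^2(\nu)$ of a deterministic number $\bar k\in[0,d/q]$. We have $\norm K_F\le\sqrt d/(\eta q)+\tr\widetilde K$ for every $\eta>0$, while $K$ does not depend on $\eta$. Hence $\E_\nu\norm K_F^2=o(1)$. By \eqref{eq:var}, $Y-\bar k$ is $o(1)$ in $L^2(\nu)$. Therefore
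\begin{equation}\label{eq:flat}
\E_\nu\varphi(Y)=\varphi(\bar k)+o(1),\qquad \E_\nu(\varrho-1)^2=o(1).
\end{equation}

Our supposition and Lemma~\ref{lem:step}(b) force $\E'\tr H\ge1-o(1)$. Since $\varrho$ is bounded, Lemma~\ref{lem:diag} gives $\E'\tr H=q^{-1}\sum_{x\in N\cap S}\gamma_x^0(S-v)+o(1)$. Thus $\sum_{x\in N\cap S}(1-\gamma_x^0(S-v))=o(d)$, and
\begin{equation}\label{eq:delta}
\delta\le2\sqrt\eta+o(1).
\end{equation}

\emph{The cost.}
Lemma~\ref{lem:step}(b) gives $\E'\tr H\le1$, so
\[
\E't\le-\frac\eps q+\E_\nu\bigl[\varrho\,(s^\tp\widetilde Hs-\tr\widetilde H)\bigr]+\E_\nu\bigl[\varrho\,s^\tp\Xi s\bigr].
\]
By Lemma~\ref{lem:gauss}(i), \eqref{eq:small} and \eqref{eq:flat}, the middle term is at most $(C\sqrt\eta+o(1))/q$.

For the last term, note that $\norm\Xi\le1/(\eta q)$ and $\norm\Xi_F\le\sqrt d/(\eta q)$. The three errors in Lemma~\ref{lem:gauss}(ii) therefore have $\nu$-expectations $o(1/q)$, $O(q^{-3/2})$ and $O(q^{-3/2})$. As $|\tr(\Xi K)|\le\tr K/(\eta q)$, replacing $\varphi'(\tr K)$ by $\varphi'(\bar k)$ costs a further $o(1/q)$. With \eqref{eq:flat} we obtain
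\[
\E_\nu\bigl[\varrho\,s^\tp\Xi s\bigr]=-\frac{2p}{r-\bar k}\,\E_\nu\tr(\Xi K)+o(1/q),
\qquad r-\bar k\ge1-o(1).
\]
The product of two positive semidefinite matrices has nonnegative trace. Hence, for every $Q\succeq0$,
\begin{equation}\label{eq:psd}
\tr(\Xi Q)=\tr(H^\eta Q)-\sum_xH^\eta_{xx}Q_{xx}\ge-\sum_xH_{xx}Q_{xx}.
\end{equation}
Take $Q=\widetilde K$. Then \eqref{eq:small} and Lemma~\ref{lem:off} give $q\,\E_\nu\tr(\Xi K)\ge-\tau-C\sqrt\eta-o(1)$. We conclude that
\begin{equation}\label{eq:cost}
q\,\E't\le-\eps+2p\tau+C\sqrt\eta+o(1).
\end{equation}

\emph{The gain.}
The function $\omega$ satisfies $\omega(\lambda t)\le\omega(t)$ for $\lambda\in[0,1]$. It also satisfies $\omega(t)\ge(p-1)t^2-p^2|t|^3$, as one checks separately for $t\le0$, $0\le t\le1$ and $t\ge1$. Put
\[
m=2\min\bigl\{\norm{H^\circ}_F^2,\norm\Xi_F^2\bigr\}\le\frac{2d}{(\eta q)^2}.
\]
Fix all signs other than $s$. By \eqref{eq:var}, $\E_st^2\ge m$, so some $\lambda\in[0,1]$ has $\E_s(\lambda t)^2=m$. Since $\lambda t$ has degree at most two in $s$ and $\varrho\le6^p$, Bonami's inequality and Cauchy--Schwarz yield
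\[
\E_s[\varrho\,\omega(t)]\ge\E_s[\varrho\,\omega(\lambda t)]
\ge(p-1)m-Cm\bigl(\E_s(\varrho-1)^2\bigr)^{1/2}-Cm^{3/2}.
\]
Averaging and using \eqref{eq:flat}, we get $\E'\omega(t)\ge(p-1)\E_\nu m-o(1/q)$.

Next, $H^\circ=\Xi+\widetilde H^\circ$. So \eqref{eq:psd} with $Q=\widetilde H$ gives
\[
m\ge2\norm\Xi_F^2-4\sum_xH_{xx}\widetilde H_{xx}.
\]
By Lemma~\ref{lem:off}, \eqref{eq:small} and \eqref{eq:delta},
\begin{equation}\label{eq:gain}
q\,\E'\omega(t)\ge2(p-1)(\tau+\tau^2)-C\sqrt\eta-o(1).
\end{equation}

\emph{Comparison.}
We have $2\tau-2(p-1)\tau^2\le1/(2(p-1))\le\eps/2$. Hence \eqref{eq:contra}, \eqref{eq:cost} and \eqref{eq:gain} imply
\[
0<-\eps/2+C\sqrt\eta+o(1).
\]
Here $C$ depends only on $p$. Choose $\eta$ with $C\sqrt\eta\le\eps/4$. The inequality then fails for all sufficiently large $d$, which proves (G2).
\end{proof}

\section{Proofs of Lemmas~\ref{lem:gauss} and~\ref{lem:step}}\label{sec:step}

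\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
In both cases put $f(x)=\varphi(x^\tp Kx)$ and $\Psi(x)=(x^\tp Qx-\tr Q)f(x)$.

\emph{Gaussian vectors.}
Let $g$ be a standard Gaussian vector. Use an orthonormal eigenbasis of $K$, with eigenvalues $\lambda_i\ge0$, and let $\hat Q$ and $\hat g$ represent $Q$ and $g$ in this basis. The function $f$ is even in each coordinate $\hat g_i$, so the off-diagonal entries of $\hat Q$ contribute nothing. Gaussian integration by parts gives
\[
\E\Psi(g)=\sum_i\hat Q_{ii}\,\E[(\hat g_i^2-1)f(g)]
=2\sum_i\hat Q_{ii}\lambda_i\,\E\bigl[\hat g_i^2\varphi'(g^\tp Kg)\bigr].
\]
If $Q\succeq0$, this is nonpositive because $\varphi'\le0$. In general, the last expectation is within $C\norm K_F$ of $\varphi'(\tr K)$, because $\varphi'$ is Lipschitz on $[0,\infty)$ and $g^\tp Kg$ has variance $2\norm K_F^2$. Thus
\[
\bigl|\E\Psi(g)-2\varphi'(\tr K)\tr(QK)\bigr|\le C\norm Q\,\norm K_F\tr K .
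\]

\emph{Replacing the coordinates.}
Since $p\ge5$, the function $f$ is of class $C^4$. On its support, $|(Kx)_i|\le\sqrt{K_{ii}\,x^\tp Kx}\le\sqrt{3K_{ii}}$. The chain rule gives $|\partial_i^jf|\le CK_{ii}^{j/2}$ for $j\le4$, and hence
\begin{equation}\label{eq:fourth}
|\partial_i^4\Psi(x)|\le C\Bigl(|x^\tp Qx-\tr Q|K_{ii}^2+|(Qx)_i|K_{ii}^{3/2}+|Q_{ii}|K_{ii}\Bigr).
\end{equation}
Take $g$ independent of $s$, and let $x^{(i)}=(g_1,\dots,g_{i-1},0,s_{i+1},s_{i+2},\dots)$. The first three moments of $s_i$ and $g_i$ agree. Replacing one coordinate at a time and applying Taylor's theorem gives
\begin{equation}\label{eq:lindeberg}
|\E\Psi(s)-\E\Psi(g)|\le\sum_i\sum_{\zeta\in\{s_i,g_i\}}
\E\Bigl[\zeta^4\sup_{|\xi|\le|\zeta|}\bigl|\partial_i^4\Psi(x^{(i)}+\xi e_i)\bigr|\Bigr].
\end{equation}
Write $x=x^{(i)}+\xi e_i$, and note that $\zeta$ is independent of $x^{(i)}$.

In case (i),
\[
|(Qx)_i|K_{ii}^{3/2}\le Q_{ii}K_{ii}+x^\tp Qx\,K_{ii}^2,\qquad
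x^\tp Qx\le2(x^{(i)})^\tp Qx^{(i)}+2\zeta^2Q_{ii}.
\]
Also $\E(x^{(i)})^\tp Qx^{(i)}\le\tr Q$. So the $i$th term of \eqref{eq:lindeberg} is at most $C(Q_{ii}K_{ii}+K_{ii}^2\tr Q)$.

In case (ii), $(Qx)_i=(Qx^{(i)})_i$ has $L^2$ norm at most $\norm Q$. Moreover,
\[
x^\tp Qx=(x^{(i)})^\tp Qx^{(i)}+2\xi(Qx^{(i)})_i,
\]
and the first summand has $L^2$ norm at most $\sqrt2\norm Q_F$. So the $i$th term is at most $C(\norm Q_FK_{ii}^2+\norm QK_{ii}^{3/2})$. Adding the Gaussian estimates proves both parts.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
For any pair with $Z(S',T')>0$ and any $x\in S'$, equation \eqref{eq:schur} gives $w_{S',T'}(R_{S'}^+)_{xx}^p\le w_{S'-x,T'}$. Therefore
\begin{equation}\label{eq:moment}
\E_{S',T'}(R_{S'}^+)_{xx}^p\le\frac{Z(S'-x,T')}{Z(S',T')}.
\end{equation}
The pair $(S-v,T-v)$ is good, so the moment bounds in (c) follow from (G1).

The pair $(S-v,T)$ is also good. If $v\in T$, this gives
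\[
\E_\nu\varphi(Y)=Z(S-v,T)/Z(S-v,T-v)\ge2^{-p}.
\]
If $v\notin T$, then $\varphi(Y)=r^p$. In both cases $\varrho\le6^p$. Each $x\in N\cap S$ has at most $q$ neighbours in $S-v$, so (G2) gives $\E_{S-v,T}\tr H\le|N\cap S|/q$.

Apply Lemma~\ref{lem:gauss}(i) with $Q=H$, conditionally on the signs other than $s$. By H\"older's inequality,
\[
\E_{S-v,T}(X-\tr H)\le2^pC\,\E_\nu\Bigl(\sum_xH_{xx}K_{xx}+\tr H\sum_xK_{xx}^2\Bigr)
\le2^pC\Bigl(\frac{4d}{q^2}+\frac{8d^2}{q^3}\Bigr)\le\frac Lq
\]
for a suitable $L=L(p)$. The function $\varphi$ is convex and nonincreasing. By \eqref{eq:density} and Jensen's inequality,
\[
\frac{Z(S,T)}{Z(S-v,T)}=\E_{S-v,T}\varphi(X)\ge\bigl(r-\E_{S-v,T}\tr H-L/q\bigr)_+^p .
\]
The expression in parentheses is at least $1-(L+1)/q\ge1/2$. This proves (a), and (b) follows from \eqref{eq:moment}. Finally, $d\mu_{S,T}/d\nu=\varrho\,\varphi(X)/\E_{S-v,T}\varphi(X)\le36^p$.
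\end{proof}

These two lemmas already give a weaker form of Theorem~\ref{thm:upper}. With $p=5$ and $r=2+L/q$, part (b) implies (G2) directly. Hence $\beta(d)\le2\sqrt q+L/\sqrt q$ for $q\ge2L+2$.

\section{Proofs of Lemmas~\ref{lem:diag} and~\ref{lem:off}}\label{sec:local}

Let $P$ be the unsigned adjacency matrix of $G$ divided by $d$. It is symmetric and nonnegative, with row sums at most one. We use two observations in the setting of Section~\ref{sec:remove}, with $\eta>0$ fixed and $s$ extended by zero to $V$.

First, let $Q$ be a matrix that does not depend on $s$ and has $\norm Q\le\eta^{-2}$. By \eqref{eq:var} and the density bound in Lemma~\ref{lem:step}(c),
\begin{equation}\label{eq:conc}
\E_{S,T}\Bigl(\frac1qs^\tp Qs-\frac1q\sum_{x\in N}Q_{xx}\Bigr)^2=o(1).
\end{equation}
Second, by \eqref{eq:schur}, removing a vertex changes $R_S^{+,\eta}$ or $R_T^{-,\eta}$ by a matrix of rank at most one and norm at most $1/\eta$.

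\begin{proof}[Proof of Lemma~\ref{lem:diag}]
\emph{The vectors $\gamma^\eta$.}
Define $\Phi_\eta:[0,1]^V\to[0,1]^V$ by $\Phi_\eta(y)_x=(2+\eta-(Py)_x)^{-1}$ for $x\in S$, and by zero for $x\notin S$. This map is increasing in $y$ and in $S$, and decreasing in $\eta$. The iterates $\Phi_\eta^j(\mathbf1)$ decrease to a fixed point $\gamma^\eta=\gamma^\eta(S)$, whose entries are at most $(1+\eta)^{-1}$. Write $h^j(S)=\Phi_0^j(\mathbf1)$.

For $a\le1$ and $b\ge0$ we have
\[
\frac1{2-a}-\frac1{2-a+b}\le\frac b{1+b}.
\]
By induction, this gives $0\le h_x^j-\gamma_x^0\le1/(j+1)$. It also shows that $b=\max_x(\gamma_x^0-\gamma_x^\eta)$ satisfies $b\le(b+\eta)/(1+b+\eta)$, whence $b\le\sqrt\eta$.

\emph{An upper bound.}
We claim that, for each fixed $j$, all admissible $(S,T)$ and all $v\in S$,
\[
\norm{(R_S^+)_{vv}}_{L^p(\mu_{S,T})}\le h_v^j(S)+o(1).
\]
For $j=0$ this follows from Lemma~\ref{lem:step}(b). Assume the claim for $j$ and apply it to $(S-v,T)$. Since $h^j(S-v)\le h^j(S)$, we get $\E_{S-v,T}\tr H\le(Ph^j(S))_v+o(1)$. Lemma~\ref{lem:step}(b) then gives the claim for $j+1$. As $j$ is arbitrary,
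\begin{equation}\label{eq:above}
\norm{(R_S^+)_{vv}}_{L^p(\mu_{S,T})}\le\gamma_v^0(S)+o(1).
\end{equation}

\emph{A lower bound.}
For the rest of this proof, expectations are under $\mu_{S,T}$. Fix $\eta>0$ and put $y_x=(R_S^{+,\eta})_{xx}\in[0,1/\eta]$. For $v\in S$, equation \eqref{eq:schur} gives $1/y_v=r+\eta-s^\tp H^\eta s$. By the two observations above,
\[
1/y_v=2+\eta-(Py)_v+e_v,\qquad \E|e_v|=o(1).
\]
Comparing with the fixed point equation, we find
\begin{equation}\label{eq:stability}
y_v-\gamma_v^\eta=y_v\gamma_v^\eta\bigl((P(y-\gamma^\eta))_v-e_v\bigr).
\end{equation}
When $y_v<\gamma_v^\eta$, we have $y_v\gamma_v^\eta\le(1+\eta)^{-2}$. Hence
\[
\max_v\E(\gamma_v^\eta-y_v)_+\le(1+\eta)^{-2}\max_v\E(\gamma_v^\eta-y_v)_++o(1),
\]
and this maximum is $o(1)$.

\emph{Concentration.}
Since $(R_S^+)_{vv}\ge y_v$, we have $\E(\gamma_v^0-(R_S^+)_{vv})_+\le\sqrt\eta+o(1)$ for every $\eta>0$. The left side is therefore $o(1)$. Together with \eqref{eq:above},
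\[
\E\bigl((R_S^+)_{vv}-\gamma_v^0\bigr)^2
=\E(R_S^+)_{vv}^2-(\gamma_v^0)^2+2\gamma_v^0\,\E\bigl(\gamma_v^0-(R_S^+)_{vv}\bigr)\le o(1).
\]
This is the lemma for $\eta=0$.

For $\eta>0$, it follows that $\E(y_v-1)_+=o(1)$. As $y$ is bounded, \eqref{eq:stability} now gives
\[
\max_v\E|y_v-\gamma_v^\eta|\le(1+\eta)^{-1}\max_v\E|y_v-\gamma_v^\eta|+o(1).
\]
So this maximum is $o(1)$. Boundedness gives the same conclusion in $L^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:off}]
\emph{An equation for products of entries.}
Consider first an arbitrary admissible pair $(S,T)$ and a sign $\kappa\in\{1,-1\}$. Put $U=R_S^{+,\eta}$, and define $W$ and a diagonal matrix $\Lambda$ by
\[
\begin{array}{lll}
W=U,&\Lambda_{xx}=\gamma_x^\eta(S)^2,&\text{if }\kappa=1,\\[2pt]
W=R_T^{-,\eta},&\Lambda_{xx}=\gamma_x^\eta(S)\gamma_x^\eta(T),&\text{if }\kappa=-1.
\end{array}
\]
Let $\Gamma_{xy}=\E_{S,T}[U_{xy}W_{xy}]$. By the Schur product theorem, $\Gamma\succeq0$. By Lemma~\ref{lem:diag}, $\Gamma_{xx}=\Lambda_{xx}+o(1)$. We claim that, uniformly over deterministic $b\in[0,1]^V$,
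\begin{equation}\label{eq:two}
\norm{\Gamma b-\Lambda b-\kappa\Lambda P\Gamma b}_\infty=o(1).
\end{equation}

The $x$th coordinate vanishes unless $x\in S$ and, when $\kappa=-1$, also $x\in T$. For such an $x$, let $s$ be the vector of signs at $x$. Let $U'$ and $W'$ be the resolvents with $x$ removed, and let $D=\diag(b)$. For $y\ne x$, equation \eqref{eq:schur} gives
\[
U_{xy}=uU_{xx}(U's)_y,\qquad W_{xy}=\kappa uW_{xx}(W's)_y.
\]
Consequently
\[
(UDW)_{xx}=U_{xx}W_{xx}\Bigl(b_x+\frac\kappa q\,s^\tp U'DW's\Bigr).
\]
All factors are bounded in terms of $\eta$. We make three replacements, each with error $o(1)$ in $L^1(\mu_{S,T})$. Lemma~\ref{lem:diag} replaces $U_{xx}W_{xx}$ by $\Lambda_{xx}$. Equation \eqref{eq:conc} replaces $q^{-1}s^\tp U'DW's$ by $q^{-1}\sum_{y\sim x}(U'DW')_{yy}$. Finally, this sum may be replaced by $d^{-1}\sum_{y\sim x}(UDW)_{yy}$, because $UDW-U'DW'$ has rank at most two and bounded norm. Since $\E_{S,T}(UDW)_{yy}=(\Gamma b)_y$, taking expectations proves \eqref{eq:two}.

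\emph{Using the equation twice.}
Now apply \eqref{eq:two} to the pair $(S-v,T-v)$ of the lemma. Let $a$ be the indicator vector of $N\cap S$, and put $b=P\Lambda a$. Both vectors lie in $[0,1]^V$ and have coordinate sum at most $d$. Also $a^\tp Pa=\tau d$. We obtain
\[
a^\tp\Gamma a=a^\tp\Lambda a+\kappa\,b^\tp\Gamma a+o(d),\qquad
a^\tp\Gamma b=a^\tp\Lambda b+\kappa\,b^\tp\Gamma b+o(d).
\]
Since $\Gamma$ is symmetric, these combine to give
\begin{equation}\label{eq:twice}
\sum_{\substack{x,y\in N\cap S\\x\ne y}}\Gamma_{xy}=\kappa\,a^\tp\Lambda b+b^\tp\Gamma b+o(d).
\end{equation}

Take $\kappa=-1$. If $v\notin T$, then $K^\eta=0$ and the first assertion is trivial. Otherwise the left side of \eqref{eq:twice} is $q^2\E_\nu\tr(\Xi K^\eta)$. The first assertion follows from $a^\tp\Lambda b\le\tau d$ and $b^\tp\Gamma b\ge0$.

Take $\kappa=1$. The left side is now $q^2\E_\nu\norm\Xi_F^2$. The definition of $\delta$ gives $a^\tp b\ge(\tau-\delta)d$ and $a^\tp\Lambda b\ge(\tau-2\delta)d$. In this case $\Gamma$ has nonnegative entries, so by Cauchy--Schwarz
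\[
b^\tp\Gamma b\ge\sum_{x\in N\cap S}b_x^2-\delta d-o(d)
\ge\frac{(a^\tp b)^2}d-\delta d-o(d)\ge(\tau^2-3\delta)d-o(d).
\]
Substituting in \eqref{eq:twice} proves the second assertion.
\end{proof}

\section{Proof of Lemma~\ref{lem:seed}}\label{sec:seed}

Each of the $q$ branches at $o$ contains one chord. We define $\psi$ on a branch using only the sign $z\in\{-1,1\}$ of that chord, and we write $e_z/q$ for the contribution of the branch to $\mathcal E$. The energy bound will follow from $(e_1+e_{-1})/2\le-u^6/9$. Whenever a vertex has been continued, we let $\psi$ vary linearly with the level, from its value at that vertex to the value $\alpha$ at the leaves.

\emph{The case $q\ge3$.}
Here $u^2\le1/3$. Summing $u^{2|x|}$ over the leaves gives $(1-2u^2)+2u^2(1-u^2)=1-2u^4$. So $\alpha=(1-2u^4)^{-1/2}\in[1,1+2u^4]$. If $\psi_v=x$ and $\psi_a=\psi_b=y$, then
\begin{equation}\label{eq:ez}
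e_z=(x-1)^2+2u^2(x-y)^2+2u^3(u-z)y^2
+\frac{(1-2u^2)(x-\alpha)^2}k+\frac{2u^2(1-u^2)(y-\alpha)^2}{kq}.
\end{equation}
Choose
\[
\Delta_z=1+u(u-z)(1+2u^2),\qquad x=\frac{1+u(u-z)}{\Delta_z},\qquad y=\frac1{\Delta_z}.
\]
We have $7/12\le\Delta_1\le1$ and $1+u\le\Delta_{-1}\le3$. The first three terms of \eqref{eq:ez} add up to $2u^3(u-z)/\Delta_z$. The average of this over $z=\pm1$ is
\[
-\frac{2u^6(1-2u^2)}{\Delta_1\Delta_{-1}}\le-\frac29u^6 .
\]
The bounds on $\Delta_z$, together with $(1-u)(1+2u^2)\le1$, give $|x-1|\le24u^3/7$ and $|y-1|\le12u/7$. Hence $|x-\alpha|\le5u^3$ and $|y-\alpha|\le3u$. The last two terms of \eqref{eq:ez} therefore total at most $43u^6/400<u^6/9$. This proves the energy bound.

All values of $\psi$ lie in $(0,2]$. The sum of $u^{2|x|}$ over the nonroot vertices is at most $2+3k$. Since $4(2+3k)<5000$, the second bound follows.

\emph{The case $q=2$.}
Now $\alpha=2/\sqrt3$. Put $c_z=\frac14-\frac z{2\sqrt2}$ and $y=(1+5c_z)^{-1}$, and set
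\[
\psi_w=(1+4c_z)y,\qquad \psi_v=(1+2c_z)y,\qquad \psi_a=\psi_b=y .
\]
Then
\[
e_z=(\psi_w-1)^2+\frac{(\psi_w-\psi_v)^2}2+\frac{(\psi_v-y)^2}2+c_zy^2
+\frac{(\psi_w-\alpha)^2}{2k}+\frac{(y-\alpha)^2}{4k}.
\]
The first four terms add up to $c_z/(1+5c_z)$, whose average over $z=\pm1$ is $-1/31$. Both $\psi_w$ and $y$ are within $1$ of $\alpha$. So $(e_1+e_{-1})/2\le-1/31+1/400<-1/72=-u^6/9$. All values of $\psi$ lie in $(0,3)$, and the sum of $u^{2|x|}$ over the nonroot vertices is $302$. This gives the second bound.\qed

\section{Why the exponent $5/2$ is optimal for cacti}\label{sec:cactus}

We sign a cactus from the outside inwards, keeping the two root responses considered in \cite{Xu} nearly equal.

\begin{proof}[Proof of Theorem~\ref{thm:cactus}]
For $q\le7$ the stated bound exceeds $d$. So assume $q\ge8$, and put $\theta=32u^3$ and $r=2+\theta^2$. We keep the notation $M^\pm$; the restriction $r\le3$ is not needed here.

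Let $\mathcal C$ be a connected signed cactus with root $o$, and suppose that $M^\pm_{\mathcal C-o}\succ0$. With $s$ the vector of signs at $o$, define
\[
\Sigma^\pm=u^2s^\tp(M^\pm_{\mathcal C-o})^{-1}s,\qquad g^\pm=(r-\Sigma^\pm)^{-1}.
\]
If $\Sigma^++\Sigma^-\le2$ and $|\Sigma^+-\Sigma^-|\le2\theta$, then
\begin{equation}\label{eq:response}
M_{\mathcal C}^\pm\succ0,\qquad g^++g^-\le2,\qquad |g^+-g^-|\le|\Sigma^+-\Sigma^-|.
\end{equation}
Indeed, $\ell=r-(\Sigma^++\Sigma^-)/2$ is at least $1+\theta^2$, so $(r-\Sigma^+)(r-\Sigma^-)\ge\ell^2-\theta^2\ge\ell\ge1$.

We prove by induction on the number of vertices that every connected rooted cactus of maximum degree at most $d$ has a signing with
\begin{equation}\label{eq:tame}
M^\pm_{\mathcal C-o}\succ0,\qquad \Sigma^++\Sigma^-\le2u^2\deg(o),\qquad |\Sigma^+-\Sigma^-|\le\theta .
\end{equation}
This is trivial for one vertex. Otherwise there are three cases.

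Suppose that $o$ is a cut vertex. Split $\mathcal C$ into two smaller cacti meeting at $o$. Their values of $\Sigma^\pm$ add. Negating the signing of one part exchanges its two values, so we can give the two differences opposite signs. Then \eqref{eq:tame} holds.

Suppose that $o$ has degree one. Root $\mathcal C-o$ at the neighbour of $o$, whose degree there is at most $q$. Then $\Sigma^\pm$ is $u^2$ times the response of $\mathcal C-o$, and \eqref{eq:response} gives \eqref{eq:tame}.

In the remaining case, $o$ has degree two and lies on a cycle $oa_1\cdots a_m$. Sign the cactus hanging at each $a_i$ by induction; its root has degree at most $q-1$. Sign the path $a_1\cdots a_m$ arbitrarily. Let $g_i^\pm$ be the responses at $a_i$ of the path $a_i\cdots a_m$ together with its hanging cacti. For $i<m$, the path adds $u^2g_{i+1}^\pm$ to the values $\Sigma^\pm$ at $a_i$. Downward induction using \eqref{eq:response} gives positive definiteness at every stage, with
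\[
g_i^++g_i^-\le2,\qquad |g_i^+-g_i^-|\le2\theta.
\]
Thus the diagonal entries of $R^\pm=(M^\pm_{\mathcal C-o})^{-1}$ at $a_1$ satisfy these bounds. By symmetry, so do those at $a_m$. Repeated use of \eqref{eq:schur} gives $|R^\pm_{a_1a_m}|=u^{m-1}\prod_ig_i^\pm\le4u$. Now
\[
\Sigma^\pm=u^2\bigl(R^\pm_{a_1a_1}+R^\pm_{a_ma_m}+2\sigma(oa_1)\sigma(oa_m)R^\pm_{a_1a_m}\bigr).
\]
Choose the two signs at $o$ so that the two cross terms have nonpositive sum. Then $\Sigma^++\Sigma^-\le4u^2$ and $|\Sigma^+-\Sigma^-|\le u^2(4\theta+16u)\le\theta$. This proves \eqref{eq:tame}.

Every component of a cactus has a vertex of degree at most two. Rooting it there and applying \eqref{eq:response}, we obtain $\norm{A_\sigma}<r\sqrt q=2\sqrt q+1024q^{-5/2}$.
\end{proof}

\section{Conclusion}

We have shown that
\[
10^{-5}(d-1)^{-5/2}<\beta(d)-2\sqrt{d-1}\le o(d^{-1/2}).
\]
This determines $\beta(d)$ up to a vanishing additive error, but it does not determine the order of that error. Theorem~\ref{thm:cactus} suggests that the order is $d^{-5/2}$ for all graphs, and we have not proved this. Theorem~\ref{thm:upper} concerns large degrees, and we have not estimated $d_0$. For small degrees it does not replace the bound of \cite{B2}.

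Whether every Ramanujan graph has a Ramanujan $2$-lift also remains open. By Theorem~\ref{thm:upper}, a counterexample of large degree would miss the Ramanujan bound by only $o(d^{-1/2})$.

\end{document}
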